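\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Pn}{\mathbb P_n}
\newcommand{\cvl}{\overset{L}{\longrightarrow}}

\title{Pointwise limit theory for maximum likelihood\\ under ordinary smooth measurement error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nonparametric maximum likelihood estimator of a distribution function when the sample is contaminated by additive noise whose characteristic function decays like $|t|^{-\beta}$. For every real $\beta>1$, and for a class of errors that includes the Laplace and gamma distributions, we prove that the estimator converges at a fixed point at the rate $n^{1/(2\beta+1)}$, and we find its limit distribution. Up to scale, the limit depends on $\beta$ only. When the likelihood is maximized over concave distribution functions, the rate becomes $n^{2/(2\beta+3)}$, and we obtain the joint limit of the estimator and its slope. The proofs show that the estimator is, locally, a shape correction of the linear deconvolution estimator. The correction is defined by an obstacle problem that extends concave majorants and convex minorants to arbitrary order.
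\end{abstract}

\section{Introduction}

In the measurement error model, one observes copies of $Y=X+\varepsilon$, where the noise $\varepsilon$ is independent of $X$ and has a known density, and one wishes to recover the distribution function $F$ of $X$. The nonparametric maximum likelihood estimator (MLE) is a natural choice, since it is a proper distribution function and needs no bandwidth. Its consistency goes back to \cite{KW} and its characterization to \cite{Lindsay}. Its rate of convergence and limit distribution at a fixed point are a long-standing problem, see \cite{GW} and \cite[Section 6]{G13}.

The local theory in the literature concerns error densities with a jump, whose characteristic function decays like $|t|^{-1}$. This is the setting of the cube root conjecture in \cite{GW}, of the results for exponential and uniform errors in \cite{J98,GJ25}, and of the isotonic inverse estimators in \cite{EJZ,Anevski}. For such errors and a concave $F$, \cite{JM} derives the limit distribution of a least squares estimator and of its slope, and conjectures that the MLE behaves in the same way. For smoother errors, the results we know of are not pointwise. In the Laplace case, for instance, \cite{S18,XJR} bound the Wasserstein error of the MLE and \cite{S19} studies linear functionals. To our knowledge, neither the exact pointwise rate nor the limit distribution has been obtained for any decay $|t|^{-\beta}$ with $\beta>1$.

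We solve this problem for all real $\beta>1$, with and without a concavity constraint. Apart from a moment condition, the assumptions on $F$ only involve a neighborhood of the point of interest. For Laplace errors the rate is $n^{1/5}$, and concavity improves it to $n^{2/7}$. In the concave model we also treat the slope when $\beta=1$. This proves the part of the conjecture of \cite{JM} that concerns the density, for error densities that are smooth on $[0,\infty)$ and rapidly decreasing. We do not prove the part that concerns $F$ itself.

Our starting point is the approach of Benjrada, Durot and Lando \cite{BDL}. They apply a deterministic shape operator, the least concave majorant, to a linear deconvolution estimator. Stability properties of the operator, such as Marshall's inequality, then carry the behavior of the linear estimator over to the constrained estimator and its slope. We use this plan for the MLE, on a shrinking neighborhood of a point. The likelihood equations express the MLE as the linear estimator plus a correction term, and after rescaling, the correction becomes a deterministic operator that does not depend on $F$. For non-integer $\beta$ this operator is not local, so that min-max formulas and arguments based on neighboring knots, as in \cite{GJWa,GJWb}, are not available. We replace them with a weighted energy inequality.

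Several tools are borrowed. Commuting the deconvolution operator with $1+ix$ is a device of \cite{NR,ST}, also used in \cite{BDL}. The global bound follows the method of \cite{vdG} for convex models. Testing a variational inequality against a weighted solution is classical \cite{KS}, the interpolation step is that of Nash \cite{Nash}, and propagating a bound from large to small scales is familiar in homogenization \cite{AL}.

Two by-products may be useful elsewhere:
\begin{enumerate}
\item uniqueness and a stability bound for a shape correction of any real order $\alpha>1$ on the whole line, see Theorems \ref{th:unique} and \ref{th:stable};
\item a family of stationary limit processes that extends the one obtained in \cite{GJWa} from integrated Brownian motion, see Theorem \ref{th:process}.
\end{enumerate}

Section \ref{sec:context} sets out the model and the assumptions. The shape correction is introduced in Section \ref{sec:shape}, and the main result is stated in Section \ref{sec:limit}. Appendix \ref{app:mult} collects estimates for Fourier multipliers, and Appendices \ref{app:context}--\ref{app:limit} contain the proofs.

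\section{Context}\label{sec:context}

\subsection{Notations}

We write $\langle x\rangle=(1+x^2)^{1/2}$ and $\mathcal F\phi(t)=\int e^{itx}\phi(x)dx$. The norm of the Sobolev space $H^\sigma=H^\sigma(\R)$ is $\|\cdot\|_\sigma$, so that $\|\cdot\|_0$ is the $L^2$-norm. The bilinear pairing of distributions and test functions is $(\cdot,\cdot)$. Measures are translated and dilated as distributions, and Lebesgue measure is identified with the constant $1$.

The multiplier with symbol $m$ is the operator $T=\mathcal F^{-1}m\mathcal F$. Its transpose $T^*$ has symbol $m(-t)$. It is called real if $m(-t)=\overline{m(t)}$. We write $m\in S^a$ if $|m^{(j)}(t)|\le C_j\langle t\rangle^{a-j}$ for all $j\geq0$.

For $L\ge1$, we set
\[
w_L(y)=(1+iy/L)^{-1},\qquad \chi_L=|w_L|^2,\qquad w=w_1.
\]

Inequality up to a constant is denoted by $\lesssim$. For random variables, $X_n\lessapprox a_n$ means that $X_n=O_p(n^\gamma a_n)$ for every $\gamma>0$. Convergence in distribution is denoted by $\cvl$.

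\subsection{Model, objective and estimators}

Let $Y_1,\dots,Y_n$ be independent copies of $Y=X+\varepsilon$, with law $P$ and empirical measure $\Pn$. The error has density $g$ and characteristic function $\varphi_\varepsilon$. If $X$ has distribution function $G$, then $Y$ has density $h_G=g\star dG$. We treat two models together, indexed by $r\in\{0,1\}$.

If $r=0$, the model contains all distribution functions on $\R$. We set $\Omega=\R$, $\mu=dF$, and $k_t=g(\cdot-t)$ for $t\in\R$.

If $r=1$, the model contains the distribution functions that vanish on $(-\infty,0)$ and are concave on $[0,\infty)$; an atom at zero is allowed. We set $\Omega=(0,\infty)$ and $\mu=-df$ on $\Omega$, where $f$ is the right derivative of $F$. For $t\ge0$, we let $k_t$ be the density of $Y$ when $X$ is uniform on $[0,t]$, with $k_0=g$.

In both cases, the densities of the model are the mixtures $\int k_t\,d\pi(t)$, where $\pi$ is a probability measure, and $d\pi=t^rd\mu$ on $\Omega$. The MLE $\hat F$ is any measurable maximizer of $\Pn\log h_G$ over the model. We define $\hat\mu$ and $\hat f$ from $\hat F$ as above, and we write
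\[
h=h_F,\qquad \hat h=h_{\hat F},\qquad u=\hat h-h.
\]
Our objective is the limit distribution of $\hat F(x_0)$, and of $\hat f(x_0)$ if $r=1$, at a fixed $x_0\in\Omega$.

\subsection{Assumptions}

\noindent{\bf Assumptions D}
{\it
\begin{enumerate}
\item $F$ belongs to the model and has finite moments of all orders.
\item On a neighborhood of $x_0$, $\mu$ has a continuous and positive density $\rho$.
\end{enumerate}}

Thus $\rho=F'$ if $r=0$, and $\rho=-F''$ if $r=1$. Away from $x_0$, the measure $\mu$ may have atoms and gaps.

\medskip
\noindent{\bf Assumptions E}
{\it
\begin{enumerate}
\item For some $\beta\ge1$ with $\beta+r>1$, $\varphi_\varepsilon$ has no zero and $1/\varphi_\varepsilon\in S^\beta$.
\item $t^\beta\varphi_\varepsilon(t)$ converges to a complex number $A\neq0$ as $t\to+\infty$.
\item Either (a) $\beta>1$ and $g(0)>0$, or (b) $g$ vanishes on $(-\infty,0)$ and $x^{1-\beta}g(x)$ extends to a $C^\infty$ function on $[0,\infty)$ that is positive at zero.
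\end{enumerate}}

The first two conditions imply that $\varphi_\varepsilon\in S^{-\beta}$, so that $g$ is continuous when $\beta>1$. Examples are the Laplace distribution ($\beta=2$), the gamma distribution with shape $\beta$, and the symmetric gamma distribution $\varphi_\varepsilon(t)=\langle t\rangle^{-\beta}$ with $\beta>1$. If $r=1$, one may also take $\beta=1$ and any decreasing density on $[0,\infty)$ that is the restriction of a Schwartz function.

We put
\[
\alpha=\beta+r,\qquad \delta=n^{-1/(2\alpha+1)},
\]
and we let $T$ be the multiplier with symbol $m(t)=(-it)^r/\varphi_\varepsilon(-t)$. Then $T^*h=\mu$ and $T^*\hat h=\hat\mu$ on $\Omega$.

\subsection{Basic properties of the estimator}

Define the signed measure $R=1-\Pn/\hat h$ and the continuous function
\[
D(t)=\int g(z-t)\,dR(z)\quad(r=0),\qquad
D(t)=\int_0^t\!\int g(z-y)\,dR(z)\,dy\quad(r=1).
\]

\begin{lemma}\label{lem:kkt}
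Under Assumptions {\bf D} and {\bf E}, an MLE exists almost surely. Every MLE satisfies $\Pn(h/\hat h)\le1$, and
\[
TD=R,\qquad D\ge0\text{ on }\Omega,\qquad \int_\Omega D\,d\hat\mu=0,\qquad \int_\Omega D\,d\mu\le1-\Pn(h/\hat h).
\]
\end{lemma}

Multiplying $TD=R$ by $\hat h$ and applying $T^*$ gives
\begin{equation}\label{eq:key}
\hat\mu=T^*\Pn+T^*(\hat h\,TD)\quad\text{on }\Omega.
\end{equation}
The first term is the unsmoothed linear deconvolution estimator of $\mu$. The second is the correction that makes it non-negative. We shall also need a preliminary global bound.

\begin{lemma}\label{lem:global}
Under Assumptions {\bf D} and {\bf E},
$\ \|u\|_{L^1}^2+\|u\|_0^2+\int_\Omega D\,d\mu\lessapprox\delta^{2\alpha}$.
\end{lemma}

\section{Shape correction of arbitrary order}\label{sec:shape}

\subsection{Definition and stability}

In this section $\alpha>1$ is arbitrary, and $\Lambda$ is the multiplier with symbol $|t|^\alpha$. Its action on functions that do not decay is recalled in Appendix \ref{app:mult}. Freezing $\hat h$ in \eqref{eq:key} suggests the following definition.

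\begin{definition}\label{def}
Let $Z$ be a real distribution on $\R$. A non-negative measure $M$ with $\sum_{k\in\mathbb Z}\langle k\rangle^{-2}M([k,k+1))^2<\infty$ is an $\alpha$-correction of $Z$ if there is a continuous function $V\ge0$ such that $wV\in L^2$,
\[
M=Z+\Lambda^2V\qquad\text{and}\qquad\int V\,dM=0.
\]
\end{definition}

For $\alpha=1$ and $Z=\mathcal Y''$, these relations would say that $\mathcal Y-V$ is convex, lies below $\mathcal Y$, and changes slope only where it touches $\mathcal Y$. This describes the greatest convex minorant, which is the operator of \cite{BDL} up to a sign. For $\alpha=2$ and $Z=\mathcal Y^{(4)}$, the function $H=\mathcal Y+V$ lies above $\mathcal Y$, has a convex second derivative, and satisfies $\int(H-\mathcal Y)\,dH'''=0$. These are the conditions that define the invelope of $\mathcal Y$ in \cite{GJWa}.

\begin{theorem}\label{th:unique}
A distribution $Z$ has at most one $\alpha$-correction.
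\end{theorem}

When it exists, we denote it by $\mathcal M_\alpha Z$. The next result is our substitute for Marshall's inequality. It bounds an approximate solution near the origin in terms of the noise $\xi$, however large the support of $V$ may be.

\begin{theorem}\label{th:stable}
Fix $1/2<s<\min(1,\alpha-1/2)$, $0<\eta\le1/(4\alpha+2)$ and $C_0\ge1$. There exist $\epsilon_0>0$ and, for each $K\ge1$, a constant $C_K$ with the following property. Let $T$ be any real multiplier whose symbol is $C^1$ and satisfies
\begin{equation}\label{eq:symbol}
C_0^{-1}|t|^\alpha\le|m(t)|\le C_0\langle t\rangle^\alpha,\qquad |m'(t)|\le C_0\langle t\rangle^{\alpha-1}.
\end{equation}
Let $V\ge0$ be continuous with compact support, let $wU\in L^2$, and let $M$ be a finite non-negative measure with $\int V\,dM=0$. Suppose that, all terms being real,
\begin{equation}\label{eq:system}
TV=qU-\xi+e,\qquad T^*U=M-\varrho+\tilde e,
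\end{equation}
where $C_0^{-1}\le q\le C_0$, $|\varrho|\le C_0$, $\varrho\ge C_0^{-1}$ on the support of $V$, $\|\tilde e\|_{1-\alpha}\le\epsilon_0$, and
\[
\|w_L\xi\|_{-s}^2+\|w_Le\|_0^2\le KL^{1+\eta}\quad\text{for all }L\ge1.
\]
Then
\begin{equation}\label{eq:apriori}
\|wV\|_{\alpha-s}+\|wU\|_s+\|wM\|_{-\alpha}+\sup_{L\ge1}L^{-1-\eta}\|w_LU\|_0^2\le C_K.
\end{equation}
\end{theorem}

\subsection{The limit process}

Let $W$ be a two-sided standard Brownian motion and $\dot W$ its derivative. Call a distribution $G$ \emph{centered} if $G(L\,\cdot)\to0$ in the sense of distributions as $L\to\infty$. This property is preserved by translations and dilations, and the only centered polynomial is zero.

\begin{theorem}\label{th:process}
Let $\alpha>1$. Almost surely, $M_\alpha=\mathcal M_\alpha(1+\Lambda\dot W)$ exists, and for each $j\in\{1,2\}$ with $j<\alpha$, there is a unique centered right-continuous function $\mathbb G_{\alpha,j}$ whose $j$th derivative is $M_\alpha-1$. The process $\mathbb G_{\alpha,j}$ is stationary and almost surely continuous at zero, and $\mathbb G_{\alpha,j}(0)$ is non-degenerate.
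\end{theorem}

\section{Limit distribution}\label{sec:limit}

We can now state the main result.

\begin{theorem}\label{th:main}
Let Assumptions {\bf D} and {\bf E} hold, and set
\[
\lambda=\left(\frac{h(x_0)}{|A|^2\rho(x_0)^2}\right)^{1/(2\alpha+1)}.
\]
\begin{enumerate}
\item In the unconstrained model, for every $\beta>1$,
\[
n^{1/(2\beta+1)}\big(\hat F(x_0)-F(x_0)\big)\cvl\rho(x_0)\,\lambda\,\mathbb G_{\beta,1}(0).
\]
\item In the concave model, for every $\beta\ge1$,
\[
n^{1/(2\beta+3)}\big(\hat f(x_0)-f(x_0)\big)\cvl-\rho(x_0)\,\lambda\,\mathbb G_{\beta+1,1}(0).
\]
\item In the concave model, for every $\beta>1$ and jointly with the previous convergence,
\[
n^{2/(2\beta+3)}\big(\hat F(x_0)-F(x_0)\big)\cvl-\rho(x_0)\,\lambda^2\,\mathbb G_{\beta+1,2}(0).
\]
\end{enumerate}
\end{theorem}

The limits are non-degenerate, so the rates are exact. The argument of $A$ plays no role: up to scale, one-sided and symmetric errors of the same order give the same limit.

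For $\alpha=2$, let $H$ be the invelope of $y^4/24-\int_0^yW$. Then $H'''(y)-y=V'''-\dot W$ is centered, so $\mathbb G_{2,1}(0)=H'''(0)$, a symmetric random variable. For standard Laplace errors, the first claim therefore reads
\[
n^{1/5}\big(\hat F(x_0)-F(x_0)\big)\cvl F'(x_0)^{3/5}\,h(x_0)^{1/5}\,H'''(0).
\]
For $\beta=1$ we have $|A|=g(0+)$, and the second claim gives the limit found in \cite{JM} for the slope of the least squares estimator. Our proof of the third claim does not extend to $\beta=1$, because the low frequencies of $\hat F-F$ are bounded through Lemma \ref{lem:global}, and this bound is negligible only if $\beta>1$.

\appendix

\section{Estimates for Fourier multipliers}\label{app:mult}

We use three standard facts about a multiplier with symbol in $S^a$ \cite[Chapter VI]{Stein}. It maps $H^\sigma$ to $H^{\sigma-a}$. Its commutator with a function in $C_c^\infty$ maps $H^\sigma$ to $H^{\sigma-a+1}$. Its kernel is smooth away from zero, with $k$th derivative $O(|x|^{-N})$ for every $N>0$ such that $N\ge1+a+k$.

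Now let $T$ only satisfy \eqref{eq:symbol}, and let $T'$ have symbol $m'$. Then $T(iy\phi)=iyT\phi-T'\phi$, so $T$ maps $\langle y\rangle^{-1}H^\sigma$ to $\langle y\rangle^{-1}H^{\sigma-\alpha}$. The same holds for $T^*$. Hence $(T\psi,\phi)=(\psi,T^*\phi)$ defines $T$ from $\langle y\rangle H^\sigma$ to $\langle y\rangle H^{\sigma-\alpha}$, and symbols multiply under composition. Taking $\phi=w_L\psi$ in the commutation rule gives
\begin{equation}\label{eq:comm}
T(w_L\psi)=w_LT\psi+L^{-1}w_LT'(w_L\psi).
\end{equation}
The same identity holds for $\bar w_L$, with a minus sign before the last term. Multiplication by $w_L$, $\bar w_L$ or $(w_L/|w_L|)^{\pm1}$ is bounded on each $H^\sigma$, uniformly in $L\ge1$. We record three consequences, all uniform in $L$.

First, if $w\psi\in L^2$, then
\begin{equation}\label{eq:elliptic}
\|w_L\psi\|_{\sigma+\alpha}\lesssim\|w_LT\psi\|_\sigma+\|w_L\psi\|_0.
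\end{equation}
Indeed, \eqref{eq:symbol} and \eqref{eq:comm} give this bound with the extra term $\|w_L\psi\|_{\sigma+\alpha-1}$. That term is finite by induction on the Sobolev index, and is absorbed by interpolation.

Second, applying \eqref{eq:comm} with $w_L$ and then with $\bar w_L$ yields
\begin{equation}\label{eq:comm2}
T(\chi_L\psi)=\chi_LT\psi+L^{-1}\bar w_LJ,\qquad \|J\|_0\lesssim\|w_L\psi\|_{\alpha-1},
\end{equation}
where $J=w_LT'(w_L\psi)-T'(\chi_L\psi)$.

Third, for a non-negative measure $M$ and every $\sigma>1/2$,
\begin{equation}\label{eq:positive}
\|w_LM\|_{-\sigma}^2\asymp\sum_{k\in\mathbb Z}\chi_L(k)\,M([k,k+1))^2.
\end{equation}
To see this, replace $w_L$ by $|w_L|$ and write the squared norm as a double integral of the Bessel kernel $\mathcal F^{-1}\langle t\rangle^{-2\sigma}$, which is continuous, positive and exponentially decreasing. In particular, the norms on the left of \eqref{eq:positive} are equivalent for all $\sigma>1/2$.

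\section{Proofs for Section \ref{sec:context}}\label{app:context}

\subsection{Proof of Lemma \ref{lem:kkt}}

Almost surely, the curve $t\mapsto(k_t(Y_i))_{i\le n}$ is continuous and tends to zero at infinity. The convex hull of this curve and the origin is compact. The product of the coordinates attains a positive maximum on it, necessarily at a mixture of total mass one. So an MLE exists.

Differentiating the log-likelihood at $\hat h$ in the direction $k_t-\hat h$ shows that $1-\Pn(k_t/\hat h)\ge0$. This function of $t$ integrates to $0$ against the mixing measure of $\hat h$, and to $1-\Pn(h/\hat h)$ against that of $h$. On $\Omega$, it equals $t^{-r}D(t)$. Finally, $TD=R$ because $D^{(r)}=g(-\,\cdot)\star R$. \hfill$\Box$

\subsection{Proof of Lemma \ref{lem:global}}

The Hellinger size of a bracket $[l_1,l_2]$ is $\|\sqrt{l_2}-\sqrt{l_1}\|_0$. We first show that for $b\ge2$, $0<\epsilon<1$ and every small $\gamma>0$, the restrictions of the model densities to $[-b,b]$ satisfy
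\begin{equation}\label{eq:entropy}
\log N_{[\,]}(\epsilon)\le C_\gamma\, b^3\,\epsilon^{-1/\alpha-\gamma}.
\end{equation}

Consider a non-negative function on an interval of length at most one, and rescale the interval to $[0,1]$. We say that the function is of type I if it and each of its derivatives are bounded by fixed constants. We say that it is of type II if it equals $c\phi$, where $0\leq c\lesssim1$, $\phi\ge1$, and $\phi$ lies in a fixed ball of the Besov space $B^\alpha_{1,\infty}[0,1]$. Balls of $C^k[0,1]$, and of $B^\alpha_{1,\infty}[0,1]$ with $\alpha>1$, have sup-norm entropy $O(\epsilon^{-1/k})$ and $O(\epsilon^{-1/\alpha})$ respectively, see \cite{BS} and \cite[Section 3.3]{ET}. For type I, use a sup-norm net of mesh $\epsilon^2$ with $k\ge2\alpha$. For type II, use nets of mesh $\epsilon$ for $\phi$ and $\sqrt c$. Both types thus have Hellinger bracketing entropy $O(\epsilon^{-1/\alpha})$.

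Let $\tau=(\epsilon/b)^3$. We show below that each model density on $[-b,b]$ is a sum of $N\lesssim b\log^2(b/\epsilon)$ functions of these types, each extended by zero outside its interval, and of a non-negative remainder. The remainder is bounded, and is $O(\tau)$ outside $O(N)$ intervals of length $O(\tau)$. We may shrink the intervals so that their endpoints lie in $\tau\mathbb Z$, moving what is lost to the remainder. The choice of the intervals then costs $O(N\log(b/\epsilon))$ in entropy. Squared Hellinger sizes are subadditive under addition of brackets, so it suffices to bracket each piece at size $\epsilon/\sqrt N$. This gives \eqref{eq:entropy}.

To obtain the decomposition, note that $g$ is bounded and $|g^{(k)}(x)|\lesssim|x|^{-k}$. Moreover, $g\in B^\beta_{1,\infty}$, because $\varphi_\varepsilon\in S^{-\beta}$ implies that the $j$th Littlewood--Paley piece of $g$ has $L^1$-norm $O(2^{-j\beta})$. Fix $a\in(0,1)$ such that $g>0$ on $[-3a,3a]$ in case (a), and on $(0,3a]$ in case (b). By scaling,
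\begin{equation}\label{eq:gscale}
g(\ell\,\cdot)/g(\ell),\ 0<\ell\le a,\ \text{ is bounded in }B^\beta_{1,\infty}[-3,3]\text{ and bounded below on }[2,3].
\end{equation}
For an interval $I$, let $3I$ be the concentric interval of triple length.

Suppose that $r=0$. Cover $[-b,b]$ by intervals $I$ of length $a$. On $I$, the part of the mixture with $t\notin3I$ is of type I. In case (a), the other part is of type II. In case (b), it is comparable to the continuous non-decreasing function
\[
\Gamma(z)=\int_{3I}(z-t)_+^{\beta-1}d\pi(t).
\]
Put the set where $\Gamma\le\tau$ in the remainder, and divide the rest of $I$ into $O(\log(1/\tau))$ intervals $[z_1,z_2]$ with $\Gamma(z_2)\le2\Gamma(z_1)$. Up to an end piece of length at most $\tau$, each is a union of $O(\log(1/\tau))$ intervals $[z_2-2\ell,z_2-\ell]$. On such an interval, the points $t>z_2-\ell$ do not contribute. The points $t\in[z_2-3\ell,z_2-\ell]$ have total mass at most $\ell^{1-\beta}\Gamma(z_2)$, and \eqref{eq:gscale} applies to their kernels. The points $t<z_2-3\ell$ in $3I$ satisfy $|g^{(k)}(z-t)|\lesssim\ell^{-k}(z_2-t)^{\beta-1}$. Hence this piece is of type II, with $c\asymp\Gamma(z_2)$.

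Suppose that $r=1$, so that $k_t(z)=t^{-1}\int_{z-t}^zg$. Cover $[-b,b]\setminus[-\tau,\tau]$ by $O(b+\log(1/\tau))$ intervals $I$, each of length $\ell\le\min(a,\mathrm{dist}(I,0)/4)$. If $t\notin3I$, then $|k_t^{(k)}|\lesssim\ell^{-k}$ on $I$. For $t\ge\ell$ this follows by differentiating the limits of the integral, and for $t<\ell$ by averaging $g^{(k)}$ over $[z-t,z]$. If $t\in3I$, then $t\ge3\ell$, $z\geq4\ell$ and $|z-t|\le2\ell$ for $z\in I$, and
\[
k_t(z)=\frac1t\int_{3\ell}^zg+\frac1t\int_{z-t}^{3\ell}g.
\]
The first term is of type I, and the second is of type II by \eqref{eq:gscale}. Both types are preserved by mixing, so \eqref{eq:entropy} is proved.

For $G$ in the model, let $v_G=(h_G-h)/(h_G+h)$ and $d_G^2=\int(h_G-h)^2/(h_G+h)$. Then
\[
Pv_G=-d_G^2/2,\qquad Pv_G^2\le d_G^2,\qquad 1-h/h_G=2v_G/(1+v_G)\le2v_G.
\]
With $\nu_n=\Pn-P$, Lemma \ref{lem:kkt} gives
\begin{equation}\label{eq:basic}
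\int_\Omega D\,d\mu+\tfrac12d_{\hat F}^2\le\sup_G\big\{2\nu_nv_G-\tfrac12d_G^2\big\}.
\end{equation}
Take $b=n^\gamma$. Since $Y$ has all moments, $P(|Y|>b)=o(1/n)$, so truncating $v_G$ to $[-b,b]$ changes the right-hand side by $o_p(1/n)$. The function $v_G$ increases with $h_G$, and $\sqrt h\,|v_G-v_{G'}|\le2|\sqrt{h_G}-\sqrt{h_{G'}}|$. Thus \eqref{eq:entropy} also bounds the $L^2(P)$ bracketing entropy of the truncated class, whose entropy integral up to $x$ is at most $\mathcal J(x)=Cb^{3/2}x^{1-1/(2\alpha)-\gamma/2}$.

Let $x_n$ solve $\mathcal J(x_n)=\sqrt n\,x_n^2$. For the truncated class and $x\ge x_n$, \cite[Lemma 3.4.2]{VW} gives
\[
\mathbb E\sup_{d_G<x}|\nu_nv_G|\lesssim\frac{\mathcal J(x)}{\sqrt n}\Big(1+\frac{\mathcal J(x)}{x^2\sqrt n}\Big)\lesssim x\,x_n.
\]
By Markov's inequality on the shells $2^jx_n\le d_G<2^{j+1}x_n$, the right-hand side of \eqref{eq:basic} is $O_p(x_n^2)$. Since $x_n^2=n^{O(\gamma)}\delta^{2\alpha}$ and $\|u\|_{L^1}^2+\|u\|_0^2\lesssim d_{\hat F}^2$, the lemma follows. \hfill$\Box$

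\section{Proofs of Theorems \ref{th:unique} and \ref{th:stable}}

\subsection{Proof of Theorem \ref{th:unique}}

Let $(M_1,V_1)$ and $(M_2,V_2)$ satisfy Definition \ref{def}. Put $V=V_1-V_2$ and $U=\Lambda V$, so that $\Lambda U=M_1-M_2$. By \eqref{eq:positive}, $wM_i\in H^{-\alpha}$. Applying \eqref{eq:elliptic} to $\Lambda^2$ shows that $wV\in H^\alpha$, whence $wU\in L^2$. Therefore,
\[
(\Lambda(\chi_LV),U)=\int\chi_LV\,d(M_1-M_2)=-\int\chi_LV_2\,dM_1-\int\chi_LV_1\,dM_2\le0.
\]
The integrals converge absolutely because $\sum_k\sup_{[k,k+1]}|wV|^2<\infty$. Combining this with \eqref{eq:comm2} and \eqref{eq:elliptic} gives
\[
\|w_LU\|_0^2\lesssim L^{-1}\big(\|w_LU\|_0+\|w_LV\|_0\big)\|w_LU\|_0.
\]
For large $L$, it follows that
\[
\|w_LU\|_0^2\lesssim L^{-2}\|w_LV\|_0^2=\int\frac{V(y)^2}{L^2+y^2}\,dy.
\]
The right-hand side tends to zero by dominated convergence, while the left-hand side increases with $L$. Hence $U=0$ and $M_1=M_2$. \hfill$\Box$

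\subsection{Proof of Theorem \ref{th:stable}}

Implicit constants do not depend on $K$ or $L$, and we take $\epsilon_0\le1$. Write
\[
a=\|w_LU\|_0,\qquad b=\int\chi_LV,\qquad N^2=KL^{1+\eta},\qquad Q=Q(L)=\int\frac{V(y)^2}{L^2+y^2}\,dy.
\]

We begin with the regularity of $U$, which comes from the positivity of $M$. Since $\|w_L\varrho\|_0\lesssim\sqrt L\le N$, the second equation in \eqref{eq:system} and \eqref{eq:comm} give $\|w_LM\|_{-\alpha}\lesssim a+N$. As $\alpha-s>1/2$, \eqref{eq:positive} gives the same bound for $\|w_LM\|_{s-\alpha}$. Using that equation again, together with \eqref{eq:elliptic} for $T^*$, we obtain
\begin{equation}\label{eq:Ureg}
\|w_LU\|_s+\|w_LM\|_{-\alpha}\lesssim a+N.
\end{equation}
The first equation in \eqref{eq:system} and \eqref{eq:elliptic} give
\begin{equation}\label{eq:Vreg}
\|w_LV\|_{\alpha-s}\lesssim a+N+L\sqrt Q.
\end{equation}
Since $s<1$, the function $J$ of \eqref{eq:comm2}, with $\psi=V$, satisfies $L^{-1}\|J\|_0\lesssim L^{-1}(a+N)+\sqrt Q$. Consequently,
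\begin{equation}\label{eq:TchiV}
\|T(\chi_LV)\|_{-s}\lesssim a+N+\sqrt Q,\qquad \|\chi_LV\|_{\alpha-1}\lesssim b+a+N+\sqrt Q.
\end{equation}
For the last bound, we used $|\mathcal F(\chi_LV)|\le b$ on $[-1,1]$ and \eqref{eq:symbol} elsewhere.

Next, we insert \eqref{eq:system} and \eqref{eq:comm2} in the identity $(T(\chi_LV),U)=(\chi_LV,T^*U)$. Since $\int\chi_LV\,dM=0$, this gives
\[
\int\chi_LqU^2+\int\chi_L\varrho V=(w_L(\xi-e),\bar w_LU)-L^{-1}(J,\bar w_LU)+(\chi_LV,\tilde e).
\]
The preceding bounds turn this into
\[
a^2+b\lesssim N(a+N)+a\big(L^{-1}(a+N)+\sqrt Q\big)+\epsilon_0\big(b+a+N+\sqrt Q\big).
\]
If $\epsilon_0$ is small enough and $L$ exceeds a constant $L_0$, we can absorb terms on the left and get
\begin{equation}\label{eq:energy}
a^2+b\lesssim N^2+Q.
\end{equation}

It remains to bound $Q$. Let $\theta=1/(2\alpha+1)$. Splitting the frequencies at $\tau\in(0,1]$ shows that
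\[
\|\chi_LV\|_0^2\lesssim\tau b^2+\tau^{-2\alpha}\|T(\chi_LV)\|_{-s}^2.
\]
With $\tau=(N^2+Q)^{-\theta}$, the bounds \eqref{eq:TchiV} and \eqref{eq:energy} yield $\|\chi_LV\|_0^2\lesssim(N^2+Q)^{2-\theta}$. On the other hand, $-Q'(L)=2L^{-3}\|\chi_LV\|_0^2$. Since $\eta\le\theta/2$, we have $(1+\eta)(2-\theta)\le2-\theta^2/2$. Hence
\[
-Q'(L)\le CK^2L^{-1-\theta^2/2}\qquad\text{whenever }L\ge L_0\text{ and }Q(L)\le1.
\]
Choose $L_1=L_1(K)\ge L_0$ so that the integral of the right-hand side over $[L_1,\infty)$ is less than one. The function $Q$ decreases continuously to zero. If $Q(L_1)>1$, then $Q(L_2)=1$ for some $L_2>L_1$, and integrating over $[L_2,\infty)$ gives a contradiction. So $Q\le1$ on $[L_1,\infty)$.

Now \eqref{eq:energy} and the monotonicity of $a$ in $L$ bound the supremum in \eqref{eq:apriori}. The other terms are bounded by \eqref{eq:Ureg} and \eqref{eq:Vreg} at $L=L_1$. \hfill$\Box$

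\section{Proofs of Theorems \ref{th:process} and \ref{th:main}}\label{app:limit}

We first show that the rescaled likelihood equations have the form \eqref{eq:system}. We then pass to the limit, and finally return from $\hat\mu$ to $\hat F$. Throughout, $1/2<s<\min(1,\alpha-1/2)$, $h_0=h(x_0)$ and $\rho_0=\rho(x_0)$. We freely discard events whose probability tends to zero.

\subsection{Localization}

The functions $k_t$, and hence all model densities, are bounded in $H^s$ on a neighborhood of $x_0$. For $r=0$ this holds because $g\in H^s$. For $r=1$ it holds because $k_t'(z)=(g(z)-g(z-t))/t$ is uniformly bounded near $x_0>0$. In particular, the model densities are uniformly H\"older continuous there. Moreover, $h_0>0$ by {\bf D}.2 and {\bf E}.3.

Fix a small open interval $I\ni x_0$, with closure in $\Omega$, on which $\rho$ and $h$ are bounded above and away from zero. By Lemma \ref{lem:global} and H\"older continuity, there is $\gamma\in(0,1/2]$ such that
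\begin{equation}\label{eq:holder}
\sup_I|u|\lessapprox\delta^\gamma,\qquad \sup_{x\in I}\frac{|\hat h(x)-h_0|}{(\delta+|x-x_0|)^\gamma}\lessapprox1.
\end{equation}
Choose $\zeta,\zeta_1\in C_c^\infty(I)$, with values in $[0,1]$, such that $\zeta=1$ near $x_0$ and $\zeta_1=1$ near the support of $\zeta$. Then $\zeta_1/\hat h$ is bounded in $H^s$. On $I$, we have $R=(u-\nu_n)/\hat h$, where $\nu_n=\Pn-P$. Since $\mathbb E\|\nu_n\|_{-s}^2\lesssim1/n=\delta^{2\alpha+1}$ and $H^s$ is an algebra,
\begin{equation}\label{eq:R}
\zeta_1R=R_1+R_2,\qquad\|R_1\|_0\lessapprox\delta^\alpha,\qquad\|R_2\|_{-s}=O_p(\delta^{\alpha+1/2}).
\end{equation}
Let $\kappa\in C_c^\infty$ be real, even and equal to one near zero, and let $\mathcal K$ be the multiplier with symbol $\kappa$.

\begin{lemma}\label{lem:local}
We have $T(\zeta D)=\zeta R+E_1+E_2$, where $\|E_1\|_1\lessapprox\delta^\alpha$ and $\|E_2\|_{1-s}=O_p(\delta^{\alpha+1/2})$.
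\end{lemma}

\begin{proof}
Let $\Pi$ have symbol $(1-\kappa)/m\in S^{-\alpha}$. Since $TD=R$, we have $D=\Pi R+\mathcal KD$. Hence
\begin{equation}\label{eq:split}
T(\zeta D)=\zeta R+B(\zeta_1R)+E_0,
\end{equation}
where $B=[T,\zeta]\Pi-\zeta\mathcal K$ maps $H^\sigma$ to $H^{\sigma+1}$, and
\[
E_0=T\big(\zeta\,\Pi((1-\zeta_1)R)+\zeta\,\mathcal KD\big).
\]
The supports of $\zeta$ and $1-\zeta_1$ are separated, and $|D(t)|\lesssim\langle t\rangle(1+\Pn(1/\hat h))$. The kernel bounds of Appendix \ref{app:mult} thus give $\|E_0\|_k\le C_k(1+\Pn(1/\hat h))$ for every $k$. By Lemma \ref{lem:kkt}, $\Pn(1/\hat h)\le\max_i1/h(Y_i)$. This is $O_p(n^3)$, because
\[
P(h(Y)<n^{-3})\le2n^{-2}+P(|Y|>n)=o(1/n).
\]
On the other hand, $\|\zeta D\|_{L^1}\lessapprox\delta^{2\alpha}$ by Lemma \ref{lem:global}, so \eqref{eq:R} and \eqref{eq:split} give $\|E_0\|_{-\alpha-1}\lessapprox\delta^\alpha$. Interpolating between these two bounds, with $k$ arbitrarily large, yields $\|E_0\|_1\lessapprox\delta^\alpha$. Take $E_1=E_0+BR_1$ and $E_2=BR_2$.
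\end{proof}

\subsection{Rescaling}

For a distribution $\psi$, write $\psi^\sharp(y)=\psi(x_0+\delta y)$. Let $T_n$ have symbol $m_n(t)=\delta^\alpha m(t/\delta)$. Then $T_n\psi^\sharp=\delta^\alpha(T\psi)^\sharp$, and \eqref{eq:symbol} holds uniformly in $n$. Set $c_n=\delta^{-\alpha}h_0E_1(x_0)$, so that $|c_n|\lessapprox1$, and define
\begin{gather*}
V_n=\delta^{-2\alpha}(\zeta D)^\sharp,\qquad U_n=\delta^{-\alpha}(\zeta_1u)^\sharp+c_n,\qquad M_n=(\zeta_1\hat\mu)^\sharp,\\
q_n=(\zeta/\hat h+1-\zeta)^\sharp,\qquad \xi_n=\delta^{-\alpha}(\zeta\nu_n/\hat h)^\sharp,\qquad \varrho_n=(\zeta_1\rho)^\sharp-c_n\delta^\alpha m(0).
\end{gather*}
The constant $c_n$ absorbs the influence of distant observations. We do not need it to be small.

By Lemma \ref{lem:kkt}, $V_n\ge0$ and $\int V_n\,dM_n=0$. By Lemma \ref{lem:local} and the identity $T^*u=\hat\mu-\mu$ on $\Omega$, the system \eqref{eq:system} holds for $T_n$, with
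\[
e_n=\big(\delta^{-\alpha}E_1^\sharp-c_nq_n\big)+\delta^{-\alpha}E_2^\sharp-\delta^{-\alpha}\big((1-\zeta)\zeta_1u\big)^\sharp,\qquad \tilde e_n=([T^*,\zeta_1]u)^\sharp.
\]
The conditions of Theorem \ref{th:stable} on $q_n$ and $\varrho_n$ are satisfied. Moreover, $q_n\to1/h_0$ and $\varrho_n\to\rho_0$ locally uniformly, in probability. Since $\langle\delta t\rangle\ge\delta\langle t\rangle$,
\[
\|\tilde e_n\|_{1-\alpha}^2\le\delta^{1-2\alpha}\|[T^*,\zeta_1]u\|_{1-\alpha}^2\lesssim\delta^{1-2\alpha}\|u\|_0^2\lessapprox\delta.
\]

Fix $0<\eta\le\min(2\gamma,1/(4\alpha+2))$ such that $\eta<\alpha-j$ for each $j\in\{1,2\}$ with $j<\alpha$. We claim that
\begin{equation}\label{eq:en}
\sup_{L\ge1}L^{-1-\eta}\|w_Le_n\|_0^2=o_p(1).
\end{equation}
We bound the contributions of the three terms of $e_n$ to $\|w_Le_n\|_0^2$, uniformly in $L$. By \eqref{eq:holder} and the embedding $H^1\subset C^{1/2}$, the first term is $\lessapprox\min(1,\delta\langle y\rangle)^\gamma\le(\delta\langle y\rangle)^{\eta/2}$, uniformly in $y$. It contributes $\lessapprox\delta^\eta L^{1+\eta}$. Next, $H^{1-s}\subset L^p$ for some $p>2$, so by H\"older's inequality the second term contributes $O_p((L\delta)^{1-2/p})$. On the support of the third term, $\chi_L\lesssim\min(1,L\delta)^2\le(L\delta)^{1+\eta}$. By Lemma \ref{lem:global}, it contributes $\lessapprox(L\delta)^{1+\eta}\delta^{-1}=\delta^\eta L^{1+\eta}$. This proves \eqref{eq:en}.

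We turn to the noise. Write $\xi_n=(\zeta_1/\hat h)^\sharp\xi_n^0$, where $\xi_n^0=\delta^{-\alpha}(\zeta\nu_n)^\sharp$. Since $n\delta^{2\alpha+1}=1$, we have $\mathbb E|(\xi_n^0,\phi)|^2\lesssim\|\phi\|_0^2$. Taking $\phi(y)=w_L(y)e^{ity}$ and integrating in $t$ gives $\mathbb E\|w_L\xi_n^0\|_{-\sigma}^2\lesssim L$ for every $\sigma>1/2$. Together with Lindeberg's theorem and Rellich's theorem, this shows that $\xi_n^0\cvl\sqrt{h_0}\,\dot W$ in $H^{-s}_{\rm loc}$.

The factor $(\zeta_1/\hat h)^\sharp$ is bounded, and its Gagliardo seminorm of order $s$ is $O(\delta^{s-1/2})$. So it multiplies $H^{\pm s}$ with bounded norm, and it tends to $1/h_0$ in $H^s_{\rm loc}$ in probability. Also, $\|w_L\xi_n\|_{-s}\lesssim\|w_{2^k}\xi_n\|_{-s}$ when $2^{k-1}\le L\le2^k$. Summing the expectation bounds over $k$, we conclude that
\begin{equation}\label{eq:noise}
\sup_{L\ge1}L^{-1-\eta}\|w_L\xi_n\|_{-s}^2=O_p(1),\qquad \xi_n\cvl h_0^{-1/2}\dot W\ \text{ in }H^{-s}_{\rm loc}.
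\end{equation}
By Theorem \ref{th:stable}, the left-hand side of \eqref{eq:apriori} for $(U_n,V_n,M_n)$, which we call $\Theta_n$, is $O_p(1)$.

\subsection{Passage to the limit}

Since $s>1/2$ and $\alpha-s>1/2$, the sequence $(U_n,V_n)$ is tight for locally uniform convergence. By \eqref{eq:positive}, $M_n$ is tight for vague convergence. Take any subsequence. By extracting a further one and using Skorokhod's representation, we may assume that $(\xi_n,U_n,V_n,M_n,\Theta_n)$ converges almost surely to some $(h_0^{-1/2}\dot W,U,V,M,\Theta)$, and that all $o_p(1)$ terms tend to zero almost surely. Then $wU_n$ and $wV_n$ converge weakly in $L^2$, the limit satisfies \eqref{eq:apriori} with bound $\Theta$, $V\ge0$, and $\int V\,dM=0$.

By {\bf E}.2, $m_n$ converges pointwise to a symbol $m_\infty$ that is positively homogeneous of degree $\alpha$, with $|m_\infty(t)|=|t|^\alpha/|A|$. Away from zero, $m_n''$ is locally bounded uniformly in $n$, so $m_n'\to m_\infty'$ there. By dominated convergence, $\langle y\rangle T_n\phi\to\langle y\rangle T_\infty\phi$ in $L^2$ for every $\phi\in C_c^\infty$, and likewise for the transposes. We can therefore pass to the limit in \eqref{eq:system}:
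\[
h_0T_\infty V=U-\sqrt{h_0}\,\dot W,\qquad T_\infty^*U=M-\rho_0.
\]
Eliminating $U$ gives
\[
M=\rho_0+\frac{\sqrt{h_0}}{|A|}\,\Xi+\frac{h_0}{|A|^2}\Lambda^2V,\qquad\text{where }\ \Xi=|A|\,T_\infty^*\dot W.
\]
Comparing covariances shows that both $\Xi$ and $\lambda^{\alpha+1/2}\Xi(\lambda\,\cdot)$ have the law of $\Lambda\dot W$. Since $\lambda^{\alpha+1/2}=\sqrt{h_0}/(|A|\rho_0)$, Theorem \ref{th:unique} gives
\begin{equation}\label{eq:ident}
\rho_0^{-1}M(\lambda\,\cdot)=\mathcal M_\alpha\big(1+\lambda^{\alpha+1/2}\Xi(\lambda\,\cdot)\big).
\end{equation}
In particular, the conditional law of $M$ given $\Xi$ is a point mass. So the correction in \eqref{eq:ident} is almost surely a measurable function of its argument, and the law of $M$ does not depend on the subsequence.

\subsection{Convergence of the primitives}

Let $\Phi_1=\hat F-F$ if $r=0$. If $r=1$, let $\Phi_2=F-\hat F$ and $\Phi_1=\Phi_2'$. Fix $j\le r+1$ with $j<\alpha$, and put $G_{j,n}=\delta^{-j}\Phi_j^\sharp$. We have $\Phi_j^{(j)}=T^*u$ on $\R$.

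We first bound the low frequencies. Since $g\star(\hat F-F)=\int_{-\infty}^{\cdot}u$ and $\mathcal F^{-1}(\kappa/\varphi_\varepsilon)$ is a Schwartz function, $\sup|\mathcal K\Phi_j|\lesssim\|u\|_{L^1}$. This is $o_p(\delta^j)$ by Lemma \ref{lem:global}. Hence, with a uniform error,
\[
G_{j,n}=S_n\tilde U_n+o_p(1),\qquad \tilde U_n=\delta^{-\alpha}u^\sharp+c_n,
\]
where $S_n$ has symbol $(1-\kappa(t/\delta))\,m_n(-t)/(-it)^j$. Here we used that $S_n$ annihilates constants. The difference $\tilde U_n-U_n$ is bounded like the third term of $e_n$. So, along our subsequence, $\tilde U_n\to U$ locally uniformly, and
\begin{equation}\label{eq:growth}
\int_{-L}^L|\tilde U_n|\le CL^{1+\eta/2}\qquad\text{for all }L\ge1,
\end{equation}
with a random $C$ that does not depend on $n$.

For every $k$, the $k$th derivative of the symbol of $S_n$ is $O(|t|^{\alpha-j-k})$, uniformly in $n$. A dyadic decomposition in $t$ and integration by parts then give
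\[
|S_n^*\phi(y)|\le C_\phi\langle y\rangle^{-1-(\alpha-j)},\qquad\phi\in C_c^\infty.
\]
Moreover, $S_n^*\phi\to S^*\phi$ uniformly, where $S$ has symbol $m_\infty(-t)/(-it)^j$. As $\eta<\alpha-j$, the bound \eqref{eq:growth} controls the tails uniformly, and
\[
(G_{j,n},\phi)\to(G_j,\phi):=\int U\,S^*\phi.
\]
The limit satisfies $G_j^{(j)}=M-\rho_0$. It is centered, since by homogeneity,
\[
(G_j(L\,\cdot),\phi)=L^{j-\alpha-1}\int U(y)\,(S^*\phi)(y/L)\,dy=O(L^{j-\alpha+\eta/2}).
\]

On each compact set and for large $n$, adding to $G_{j,n}$ the $j$-fold integral of $\rho^\sharp$ from zero gives a non-decreasing function if $j=1$, and a convex function if $j=2$. For such functions, convergence as distributions implies convergence at every continuity point of the limit. Thus
\begin{equation}\label{eq:point}
G_{j,n}(0)\to G_j(0)\qquad\text{if }G_j\text{ is continuous at zero.}
\end{equation}

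\subsection{Proof of Theorem \ref{th:process}}

Apply the above with an exponential $X$ and gamma errors of shape $\alpha-r$, taking $r=0$ if $\alpha\le2$ and $r=1$ otherwise. By \eqref{eq:ident}, $M_\alpha$ exists almost surely, and $G_j(\lambda\,\cdot)/(\rho_0\lambda^j)$ provides the centered primitives. Two such primitives differ by a centered polynomial, so they coincide.

Definition \ref{def} and the law of $\Lambda\dot W$ are invariant under translations, so uniqueness implies stationarity. Since $M_\alpha$ has at most countably many atoms, stationarity and Fubini's theorem give $M_\alpha(\{0\})=0$ almost surely. Hence $\mathbb G_{\alpha,j}$ is almost surely continuous at zero.

If $\mathbb G_{\alpha,j}(0)$ were degenerate, the process would be constant by stationarity. Then $M_\alpha$ would be Lebesgue measure, so that $V=0$ in Definition \ref{def}. This would force $\Lambda\dot W=0$, which is false. \hfill$\Box$

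\subsection{Proof of Theorem \ref{th:main}}

By \eqref{eq:ident} and the uniqueness of centered primitives, the functions $G_j(\lambda\,\cdot)/(\rho_0\lambda^j)$ have jointly the law of the $\mathbb G_{\alpha,j}$. They are almost surely continuous at zero by Theorem \ref{th:process}, so \eqref{eq:point} applies. The limit law is the same for all subsequences. Therefore,
\[
\delta^{-j}\Phi_j(x_0)\cvl\rho_0\lambda^j\,\mathbb G_{\alpha,j}(0),
\]
jointly for all $j\le r+1$ with $j<\alpha$. The cases $(r,j)=(0,1)$, $(1,1)$ and $(1,2)$ are the three claims. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Anevski} D. Anevski. Deconvolution under monotonicity assumptions for dependent data. arXiv:2612.04569, 2026.

\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.}, 40:803--847, 1987.

\bibitem{BDL} M. E.-S. Benjrada, C. Durot and T. Lando. Inference for concave distribution functions under measurement error. arXiv:2601.04906, 2026.

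\bibitem{BS} M. S. Birman and M. Z. Solomjak. Piecewise-polynomial approximations of functions of the classes $W_p^\alpha$. \emph{Math. USSR Sb.}, 2:295--317, 1967.

\bibitem{ET} D. E. Edmunds and H. Triebel. \emph{Function Spaces, Entropy Numbers, Differential Operators}. Cambridge University Press, 1996.

\bibitem{G13} P. Groeneboom. Nonparametric (smoothed) likelihood and integral equations. arXiv:1205.1984, 2012.

\bibitem{GJ25} P. Groeneboom and G. Jongbloed. Nonparametric estimation in uniform deconvolution and interval censoring. arXiv:2504.14555, 2025.

\bibitem{GJWa} P. Groeneboom, G. Jongbloed and J. A. Wellner. A canonical process for estimation of convex functions: the ``invelope'' of integrated Brownian motion $+t^4$. \emph{Ann. Statist.}, 29:1620--1652, 2001.

\bibitem{GJWb} P. Groeneboom, G. Jongbloed and J. A. Wellner. Estimation of a convex function: characterizations and asymptotic theory. \emph{Ann. Statist.}, 29:1653--1698, 2001.

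\bibitem{GW} P. Groeneboom and J. A. Wellner. \emph{Information Bounds and Nonparametric Maximum Likelihood Estimation}. Birkh\"auser, 1992.

\bibitem{J98} G. Jongbloed. Exponential deconvolution: two asymptotically equivalent estimators. \emph{Statist. Neerlandica}, 52:6--17, 1998.

\bibitem{JM} G. Jongbloed and F. H. van der Meulen. Estimating a concave distribution function from data corrupted with additive noise. \emph{Ann. Statist.}, 37:782--815, 2009.

\bibitem{KW} J. Kiefer and J. Wolfowitz. Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters. \emph{Ann. Math. Statist.}, 27:887--906, 1956.

\bibitem{KS} D. Kinderlehrer and G. Stampacchia. \emph{An Introduction to Variational Inequalities and Their Applications}. Academic Press, 1980.

\bibitem{Lindsay} B. G. Lindsay. The geometry of mixture likelihoods: a general theory. \emph{Ann. Statist.}, 11:86--94, 1983.

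\bibitem{Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.}, 80:931--954, 1958.

\bibitem{NR} R. Nickl and M. Rei{\ss}. A Donsker theorem for L\'evy measures. \emph{J. Funct. Anal.}, 263:3306--3332, 2012.

\bibitem{S18} C. Scricciolo. Bayes and maximum likelihood for $L^1$-Wasserstein deconvolution of Laplace mixtures. \emph{Stat. Methods Appl.}, 27:333--362, 2018.

\bibitem{S19} C. Scricciolo. On asymptotically efficient maximum likelihood estimation of linear functionals in Laplace measurement error models. arXiv:1902.00653, 2019.

\bibitem{ST} J. S\"ohl and M. Trabs. A uniform central limit theorem and efficiency for deconvolution estimators. \emph{Electron. J. Stat.}, 6:2486--2518, 2012.

\bibitem{Stein} E. M. Stein. \emph{Harmonic Analysis}. Princeton University Press, 1993.

\bibitem{vdG} S. van de Geer. \emph{Empirical Processes in M-Estimation}. Cambridge University Press, 2000.

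\bibitem{VW} A. W. van der Vaart and J. A. Wellner. \emph{Weak Convergence and Empirical Processes}. Springer, 1996.

\bibitem{EJZ} B. van Es, G. Jongbloed and M. van Zuijlen. Isotonic inverse estimators for nonparametric deconvolution. \emph{Ann. Statist.}, 26:2395--2406, 1998.

\bibitem{XJR} Y. Xiong, N. P. Ju and V. Rao. Statistical properties of nonparametric MLE under Laplace noise. arXiv:2608.25997, 2026.

\end{thebibliography}

\end{document}
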